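\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Periods of log Calabi--Yau pairs]
{Periods of log Calabi--Yau pairs:\\ good reduction and surjectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oH}{\overline H}
\newcommand{\oV}{\overline V}
\newcommand{\oS}{\overline S}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
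\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper concerns log Calabi--Yau pairs with maximal boundary. Such a
pair consists of a smooth projective variety $X$ and a simple normal
crossing divisor $E\in|-K_X|$ with a zero--dimensional stratum. The
integrals of the volume form of $X\setminus E$ over the cycles of lowest
weights define a point of an algebraic torus $T$, which depends only on
the deformation type. Our aim is to prove that this period map is
surjective, in every dimension and for every deformation type.

For surfaces, the theory goes back to Looijenga \cite{Loo81} and was
completed by Gross, Hacking and Keel \cite{GHK15}; see also Friedman
\cite{Fri15}. Surjectivity is proved there by construction. Up to blowing
up nodes of $E$, the surface is a blowup of a toric surface at boundary
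points, and one moves these points. The member with period $1\in T$ is the
one that appears in homological mirror symmetry \cite{HK22}. Lutz
\cite{Lut24} has proved a generic Torelli theorem for a class of
threefolds obtained by blowing up toric varieties.

From dimension three on, toric models need not exist \cite{Kal20}, and no
general construction of the members of a deformation class is known.
Deformations are unobstructed \cite{KKP08,LRW19}, which shows that the
periods fill a dense subset of $T$. Hacking, Keel and Yu \cite{HKY}
conjecture that the compactified moduli space of pairs with an ample
divisor is finitely covered by a toric variety. This was proved for surfaces
by Alexeev, Arg\"uz and Bousseau \cite{AAB}. We do not prove that
conjecture, and we do not use it.

For K3 surfaces there is another route to surjectivity, due to Kulikov
\cite{Kul77} and Persson--Pinkham \cite{PP81}: take a family whose periods
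converge to the given point, and fill in the special fiber. It was
extended to hyperk\"ahler manifolds in \cite{KLSV18} by means of the
minimal model program. In those cases the period point controls the whole
relevant Hodge structure. In ours it does not. The fibers of the period
map can have positive dimension, and a family with convergent periods can
break into pieces. So one has to find the right family.

Mild singularities are to be expected in the limit. We call a special fiber
\emph{good} if the total space is dlt along it and it is reduced and
irreducible. It is then a dlt log Calabi--Yau pair with the same dual
complex as the general fiber, and its singularities outside the boundary
are canonical. Our main result, Theorem~\ref{thm:surj}, says that
\emph{every point of $T$ is the period of a good special fiber}. We also
show that a one--parameter family acquires a good fiber after a base change
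if and only if the logarithm of monodromy kills the limit volume form
(Theorem~\ref{thm:criterion}). It follows that a family over a complete
curve with good reduction everywhere is isotrivial
(Theorem~\ref{thm:complete}).

The proof starts by adding an ample divisor $\Theta$, so that limits exist
and are unique. This device was used for varieties with a group action by
Alexeev \cite{Ale02} and Alexeev--Brion \cite{AB04}, and for arbitrary
Calabi--Yau pairs by Koll\'ar--Xu \cite{KX20} and Birkar \cite{Bir23}. Most
of the resulting limits are reducible. We show that the differential of
the periods of $(X\setminus E,\Theta\setminus E)$ detects all moduli of the
limit. Unless the limit is good up to a small modification, it detects the
smoothing direction as well. The fibers of the compactified period map are
too large to allow this extra direction, so they contain good limits.

Section~\ref{sec:defs} fixes the terminology, and
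Section~\ref{sec:triples} introduces the divisor $\Theta$. The local study
of degenerations occupies Section~\ref{sec:deg}. The two main theorems are
deduced in Section~\ref{sec:period}. Section~\ref{sec:complete} treats
complete curves, and the last section says what is left open.

\section{Main definitions}\label{sec:defs}

We work over $\bC$ and follow \cite{Kol13} for singularities of pairs.

\begin{definition}
A \emph{maximal pair} $(X,E)$ consists of a connected smooth projective
variety $X$ of dimension $n\ge2$ and an snc divisor $E\in|-K_X|$ that has a
zero--dimensional stratum. A \emph{family} of maximal pairs is a smooth
projective morphism with a relative snc divisor, whose fibers are maximal
pairs.
\end{definition}

Here the strata are $X$ and the connected components of the intersections
of components of $E$. Every stratum contains a zero--dimensional one
\cite[Thm.~4.40]{Kol13}. By adjunction and \cite[Prop.~19]{KX16}, every
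stratum is therefore rationally connected. In particular $H^i(X,\cO_X)=0$
for $i>0$. We put $U=X\setminus E$ and $H=H^n(U)$, with its mixed Hodge
structure.

\begin{lemma}\label{lem:hodge}
The space $F^nH=H^0(X,K_X+E)$ is a line, and it maps isomorphically to
$\Gr^W_{2n}H$. Moreover $\Gr^W_{2n-1}H=0$, and $\Gr^W_{2n-2}H$ has type
$(n-1,n-1)$.
\end{lemma}

\begin{proof}
The piece $\Gr^W_{2n-d}H$ is a subquotient of the sum of the $H^d(Z)(d-n)$,
where $Z$ runs over the strata of dimension $d$. For $d>0$ we have
$H^{d,0}(Z)=0$, and all the statements follow.
\end{proof}

Thus, in $H_n(U,\bZ)$ modulo torsion, $W_{-2n}$ is infinite cyclic. Choose
a generator $\gamma$ and put
$$
\Lambda=W_{-2n+2}/\bZ\gamma,\qquad T=\Hom(\Lambda,\bC^*).
$$
We always normalize the volume form $\Omega\in H^0(X,K_X+E)$ by
$\int_\gamma\Omega=1$.

\begin{definition}
The \emph{period point} $p\in T$ of $(X,E)$ is the character
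$$
\delta\mapsto p_\delta=\exp\Big(2\pi i\int_\delta\Omega\Big).
$$
A \emph{marking} of a family is a flat choice of $\gamma$ together with a
trivialization of the local system $\Lambda$.
\end{definition}

The monodromy on $\Lambda$ preserves a definite form, so every family can
be marked after a finite \'etale base change. Let $\nabla$ be the
Gauss--Manin connection of a marked family over a smooth variety $S$. Since
$\int_\gamma\Omega$ is constant, $\nabla\Omega$ takes values in
\begin{equation}\label{eq:top}
F^{n-1}H\cap W_{2n-2}H\ \simeq\ \Gr_F^{n-1}H=H^1(X,\Omega_X^{n-1}(\log E)).
\end{equation}
It is the contraction of the Kodaira--Spencer map with $\Omega$. The space
\eqref{eq:top} surjects onto $\Gr^W_{2n-2}H=\Hom(\Lambda,\bC)$, and
\begin{equation}\label{eq:dlog}
d\log p_\delta=2\pi i\,\langle\nabla\Omega,\delta\rangle .
\end{equation}
These forms have logarithmic poles at infinity, so the \emph{period map}
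$p:S\to T$ is algebraic. It is dominant if the Kodaira--Spencer map is
surjective.

\begin{definition}\label{def:good}
Let $(C,0)$ be a smooth pointed curve, with a family of maximal pairs over
$C^*=C\setminus0$. A \emph{good model} is an extension to a flat projective
morphism $\cX\to C$, with $\cX$ normal, such that:
\begin{enumerate}
\item the fiber $X_0$ is reduced and irreducible;
\item the pair $(\cX,\cE+X_0)$ is dlt, and $K_{\cX}+\cE\sim0$ near $X_0$.
\end{enumerate}
Here $\cE$ is the closure of the boundary. The family has
\emph{potentially good reduction} at $0$ if it has a good model after a
nonconstant base change $(C',0')\to(C,0)$.
\end{definition}

\begin{remark}\label{rem:good}
In a good model, $(X_0,E_0)$ is dlt and $K_{X_0}+E_0\sim0$, by adjunction.
Hence $X_0\setminus E_0$ has canonical singularities. Suppose that the
strata of $\cE$ have connected general fibers, as one can arrange by a base
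change. Each of them then meets $X_0$ in a connected set, which is normal by
\cite[Thm.~4.16]{Kol13}. So $E_0$ has the same dual complex as the boundary
of a general fiber.

If the family is marked and its period map extends to $C$, we call $p(0)$
the \emph{period of the special fiber}. When that fiber is a maximal pair,
this is its period point.
\end{remark}

For an example, let $W\subset\bP^3$ be a quadric that is transversal to the
toric boundary strata. Blow up $W\times\{0\}$ in $\bP^3\times\bP^1$, and let
$E$ be the strict transform of the toric boundary. When $W$ acquires a node
in the torus, $X$ acquires a point $uv=x^2+y^2+z^2$ outside $E$. This is a
good fiber. It has no crepant resolution, which is why
Definition~\ref{def:good} does not ask for smoothness.

\section{Triples}\label{sec:triples}

\begin{definition}
A \emph{smooth triple} $(X,E,\Theta)$ is a maximal pair with a smooth very
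ample divisor $\Theta$, such that $E+\Theta$ is snc and
$H^1(X,\cO_X(\Theta))=0$. We put $V=H^n(U,\Theta\cap U)$.
\end{definition}

The Hodge filtration of $V$ has graded pieces
$$
\Gr_F^kV=H^{n-k}\big(X,\Omega_X^k(\log(E+\Theta))(-\Theta)\big).
$$
Since $H^{n-1}(\Theta\cap U)$ has weights at most $2n-2$, the map $V\to H$
is an isomorphism on $F^n$ and on $\Gr^W_{2n}$. So $\Omega$ defines a class
in $V$, and \eqref{eq:top} holds for $V$ too. Contraction with $\Omega$
identifies $H^1(X,T_X(-\log(E+\Theta)))$ with $\Gr_F^{n-1}V$.

\begin{lemma}\label{lem:sequence}
There is an exact sequence
$$
0\to H^0(T_X(-\log E))\to H^0(\cO_\Theta(\Theta))\to\Gr_F^{n-1}V
\to\Gr_F^{n-1}H\to0 .
$$
\end{lemma}

\begin{proof}
Take the cohomology of
$$
0\to T_X(-\log(E+\Theta))\to T_X(-\log E)\to\cO_\Theta(\Theta)\to0 .
$$
The first sheaf has no sections because $K_X+E+\Theta$ is ample. The last
has no $H^1$ because $H^1(\cO_X(\Theta))=H^2(\cO_X)=0$.
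\end{proof}

\begin{definition}
A \emph{stable triple} consists of a connected projective slc pair $(X,E)$
with $E$ reduced and $K_X+E\sim_{\bQ}0$, and an ample effective
$\bQ$--Cartier Weil divisor $\Theta$, such that $(X,E+\varepsilon\Theta)$
is slc for $0<\varepsilon\ll1$.
\end{definition}

In a family $(\cX,\cE,\Theta)\to B$ of stable triples over a smooth base,
one requires that $\cX$ be flat and projective over $B$, that $\Theta$ be
$\bQ$--Cartier, and that $K_{\cX}+\cE\sim_{\bQ,B}0$. We use the following
result of \cite{KX20,Bir23}, which rests on the general theory of
\cite{Kol23}.

\begin{theorem}\label{thm:moduli}
Stable triples with given dimension $n$ and degree $\Theta^n$ have finite
automorphism groups and a projective coarse moduli space $M$. A family over
the fraction field of a discrete valuation ring extends to a family of
stable triples after a finite extension.
\end{theorem}

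\section{Degenerations}\label{sec:deg}

\subsection{Stable and semistable models}

Let $B$ be a smooth affine variety with a smooth irreducible divisor
$G=(t=0)$. Consider a marked family of smooth triples over
$B^*=B\setminus G$.

\begin{definition}
The family is \emph{prepared} if it comes with:
\begin{enumerate}
\item an extension to a family of stable triples $(\cX,\cE,\Theta)\to B$;
\item a projective birational morphism $\pi:\cY\to\cX$ from a smooth
variety, which is an isomorphism over $B^*$.
\end{enumerate}
Write $g:\cY\to B$ for the composition, $\cE_Y$ and $\Theta_Y$ for the
strict transforms, and $X_G$, $Y_G$ for the pullbacks of $G$. We require
that $\Sigma=Y_G+\cE_Y+\Theta_Y$ be a reduced snc divisor, and that its
strata in $Y_G$ be smooth over $G$.
\end{definition}

Any family can be prepared after a finite base change and after shrinking
$B$ around the generic point of $G$. This follows from
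Theorem~\ref{thm:moduli} and semistable reduction \cite{KKMS73}. The pair
$(\cX,\cE+X_G)$ is lc, by inversion of adjunction.

For a prepared family, the monodromy around $G$ is unipotent. Let $\oH$ and
$\oV$ be Deligne's canonical extensions to $B$. They commute with further
base change. We need the following standard facts.
\begin{enumerate}
\item[(H1)] The variations are admissible. In particular, the sheaves
$\Gr_F\Gr^W$ of the canonical extensions are locally free, and a morphism
of variations has constant rank on each $\Gr^k_F$ over all of $B$.
\item[(H2)] One has
$\Gr_F^k\oV=R^{n-k}g_*\big(\Omega^k_{\cY/B}(\log\Sigma)(-\Theta_Y)\big)$.
The same formula with $\Theta_Y$ omitted gives $\Gr_F^k\oH$.
\item[(H3)] On these graded pieces, $\nabla$ induces the cup product with
the logarithmic Kodaira--Spencer class.
\end{enumerate}
For $H$, see \cite{SZ85,Kas86} and, for (H3), \cite[1.4.1.7]{Kat72}. The
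case of $V$ follows, because its logarithmic de Rham complex is the kernel
of the restriction map from that of $U$ to that of $\Theta\cap U$, and this
map has constant rank on cohomology by (H1).

Let
$$
\varphi:T_B(-\log G)\to\Gr_F^{n-1}\oV,\qquad\xi\mapsto\nabla_\xi\Omega .
$$
By \eqref{eq:top} and (H1), the form $\nabla\Omega$ has no pole along $G$ if
and only if $\varphi$ kills the canonical section $t\partial_t$ of
$T_B(-\log G)|_G$.

\begin{lemma}\label{lem:A}
The form $\Omega$ trivializes $\omega_{\cX/B}(\cE)$. As a section of
$\omega_{\cY/B}(\cE_Y)$, it vanishes along an effective $\pi$--exceptional
divisor $A$.
\end{lemma}

\begin{proof}
On $\cX$, the divisor of $\Omega$ is supported on $X_G$ and is
$\bQ$--linearly trivial over $B$. Since $X_G$ is reduced and the fibers are
connected, this divisor is $kX_G$ for an integer $k$. As $(\cX,\cE+X_G)$ is
lc, the divisor of $t^{-k}\Omega$ on $\cY$ is effective and exceptional.
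Hence $t^{-k}\Omega$ generates $g_*\omega_{\cY/B}(\cE_Y)=F^n\oH$. By (H1)
this line bundle maps isomorphically to $\Gr^W_{2n}\oH$, which is generated
by $\Omega$. So $k=0$.
\end{proof}

We identify $\omega_{\cY/B}(\cE_Y)$ with $\cO_{\cY}(A)$, so that $\Omega$
becomes the canonical section $1_A$.

\subsection{Vector fields on the special fiber}

\begin{lemma}\label{lem:lift}
Let $\xi$ be a section of $T_B(-\log G)$. Then $\varphi(\xi)$ vanishes along
$G$ if and only if $\xi\otimes1_A$ lifts to a section
$$
\tilde\xi\in H^0\big(Y_G,\,T_{\cY}(-\log\Sigma)(A)|_{Y_G}\big).
$$
\end{lemma}

\begin{proof}
Consider the exact sequence of vector bundles
$$
0\to\cF\to T_{\cY}(-\log\Sigma)(A)\to g^*T_B(-\log G)(A)\to0 .
$$
Here
$\cF=T_{\cY/B}(-\log\Sigma)(A)=\Omega^{n-1}_{\cY/B}(\log\Sigma)(-\Theta_Y)$.
By (H2) and (H3), the coboundary of $\xi\otimes1_A$ is $\pm\varphi(\xi)$.
Now restrict the sequence to $Y_G$, and use that
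$H^1(\cY,\cF)/tH^1(\cY,\cF)$ injects into $H^1(Y_G,\cF|_{Y_G})$.
\end{proof}

The field $\tilde\xi$ has poles along $A$. The next lemma shows that they
disappear once $A$ is contracted.

\begin{lemma}\label{lem:descent}
Let $\pi':\cY\to\cX'$ be a projective birational morphism over $B$ to a
normal variety. Assume that it is an isomorphism over $B^*$ and that $A$ is
$\pi'$--exceptional. Then $\pi'_*\cO_{Y_G}(A)=\cO_{X'_G}$.
\end{lemma}

\begin{proof}
We have $\pi'_*\cO_{\cY}(A)=\cO_{\cX'}$. So it suffices to show that
$R^1\pi'_*\cO_{\cY}(A)=0$, that is, $R^1\pi'_*\omega_{\cY}(\cE_Y)=0$. Every
stratum of $\cE_Y$ dominates $B$, so it maps birationally onto its image in
$\cX'$. For a component $D$ of $\cE_Y$, with $D'=\cE_Y-D$, there is an exact
sequence
$$
0\to\omega_{\cY}(D')\to\omega_{\cY}(\cE_Y)\to\omega_D(D'|_D)\to0 .
$$
The vanishing follows from the Grauert--Riemenschneider theorem, by
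induction on the number of components.
\end{proof}

Let $\tilde\xi$ be as in Lemma~\ref{lem:lift}, and let $\alpha$ be a section
of $\Omega^1_{\cY}(\log\Sigma)$ over the preimage of an open subset of
$\cX'$. By Lemma~\ref{lem:descent}, the pairing
$\langle\tilde\xi,\alpha\rangle$ is a regular function on the corresponding
open subset of $X'_G$. The same holds in the analytic topology. Define
$$
\zeta(f)=\langle\tilde\xi,df\rangle,\qquad f\in\cO_{\cX'} .
$$
If the pullback of $f$ is invertible outside $\Sigma$, then $d\log f$ is a
logarithmic form, and
\begin{equation}\label{eq:log}
\zeta(f)=f\,\langle\tilde\xi,d\log f\rangle\in f\,\cO_{X'_G}.
\end{equation}
In particular $\zeta(t)=0$. So $\zeta$ is a derivation of $\cO_{X'_G}$. It
lifts the vector field $\xi_G$ induced by $\xi$ on $G$.

\begin{lemma}\label{lem:torelli}
Suppose that $\varphi(\xi)$ vanishes along $G$. Then $\xi_G$ is tangent to
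the fibers of the moduli map $G\to M$. If $\xi_G=0$, then $\zeta=0$ on
$X_G$.
\end{lemma}

\begin{proof}
Take $\cX'=\cX$. The family $\cX\to B$ is smooth at the generic points of
$\cE\cap X_G$ and $\Theta\cap X_G$. Applying \eqref{eq:log} to local
equations there, we see that $\zeta$ is tangent to both divisors. Since
$X_G\to G$ is proper, the local flow of $\zeta$ identifies the stable
triples along each integral curve of $\xi_G$. This proves the first
statement. If $\xi_G=0$, the flow consists of automorphisms of the stable
triples, and these form finite groups.
\end{proof}

\subsection{Good reduction of triples}

\begin{theorem}\label{thm:triples}
Consider a marked family of smooth triples over $C^*$, with unipotent
monodromy at $0$. Assume that $\nabla\Omega$, as a form with values in
$\oV$, has no pole at $0$. Then, after a base change, a small modification
of the stable model is a good model.
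\end{theorem}

\begin{proof}
The hypothesis is preserved by base change. So we may assume that the
family is prepared and that all strata of $\cE$ have irreducible general
fibers. In particular, the zero--dimensional strata of the fibers form
sections $\sigma$. Let $\tilde\xi$ be a lift of $\xi=t\partial_t$. Then
$\langle\tilde\xi,d\log t\rangle=1$, and $\zeta=0$ on $X_0$ by
Lemma~\ref{lem:torelli}.

\smallskip
\emph{Step 1: $X_0$ is normal.}
Otherwise it has a double locus. At a general point of that locus, $\cX$ is
analytically the product of $(xy=t^k)$, with $k\ge1$, and a smooth germ. The
functions
$$
a=\langle\tilde\xi,d\log x\rangle,\qquad b=\langle\tilde\xi,d\log y\rangle
$$
are regular on $X_0$, and $a+b=k$. By \eqref{eq:log} we have $xa=yb=0$ on
$X_0$. So both $a$ and $b$ vanish along $x=y=0$, a contradiction. Since
$X_0$ is connected, it is also irreducible.

\smallskip
\emph{Step 2: a small modification.}
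The pair $(\cX,\cE)$ has no lc center in $X_0$, because $(\cX,\cE+X_0)$ is
lc. It is snc outside $X_0$, so it is dlt. By \cite[Cor.~1.37]{Kol13} there
is a small projective $\bQ$--factorial modification $\cX'\to\cX$, which is
an isomorphism over $C^*$. Its special fiber $X'_0$ is reduced and
irreducible, the pair $(\cX',\cE'+X'_0)$ is lc, and all components of $\cE'$
are $\bQ$--Cartier.

These properties survive a base change. So we may choose $\cY$ anew, in such
a way that it dominates $\cX'$, and then choose $\tilde\xi$ anew. The
derivation $\zeta$ of $X'_0$ vanishes generically, hence identically.

We claim that $(\cX',\cE'+X'_0)$ is snc at each point $\sigma(0)$. Through
this point pass $n+1$ reduced $\bQ$--Cartier components of the boundary. By
\cite[Prop.~34]{dFKX17}, the germ is the quotient of $\bC^{n+1}$, with its
coordinate hyperplanes, by a finite diagonal group $\Gamma$. We may assume
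that $\Gamma$ contains no pseudoreflections. Since $X'_0=(t=0)$ is reduced,
the invariant function $t$ can be taken as one of the coordinates. So
$\Gamma$ fixes the $t$--axis pointwise. The image of this axis is $\sigma$,
and $\cX'$ is smooth at the general point of $\sigma$. Hence $\Gamma$ is
trivial.

\smallskip
\emph{Step 3: the one--dimensional strata do not break.}
Let $Z\subset\cX'$ be the closure of a one--dimensional stratum of the
generic fiber. The general fiber of $Z\to C$ is a projective line, and $Z$
contains exactly two of our sections, say $\sigma$ and $\sigma'$. By Step~2,
the points $\sigma(0)$ and $\sigma'(0)$ are distinct, and $Z\to C$ is smooth
at both. Let $\ell$ and $\ell'$ be the components of the special fiber of
$Z$ through these points. We claim that $\ell=\ell'$.

The strict transform $Z_Y\subset\cY$ is a smooth surface. Its special fiber
$R$ is a connected nodal curve of arithmetic genus zero, and we regard
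$\ell$ and $\ell'$ as components of $R$. The Poincar\'e residue identifies
$\cO_R(A)$ with $\omega_R(\sigma+\sigma')$. The space of sections of this
sheaf is one--dimensional. The section $1_A$ does not vanish identically on
$\ell$ or on $\ell'$, because $\Omega$ generates $\omega_{\cX'/C}(\cE')$ at
the snc points $\sigma(0)$ and $\sigma'(0)$.

After shrinking $C$, choose a rational function $w$ on $Z_Y$ whose divisor
outside $R$ is $\sigma-\sigma'$. The field $\tilde\xi$ is tangent to $Z_Y$,
so we can pair it with $d\log w$. The result is a section of $\cO_R(A)$,
hence equal to $c\cdot1_A$ for a constant $c$.

The rational vector field induced by $\tilde\xi$ on $\ell$ kills all
functions that come from $\cX'$, so it is zero. With $k=\ord_\ell w$, this
gives
$$
0=\langle\tilde\xi,d\log(w/t^k)\rangle|_\ell=c-k .
$$
The restriction of $w/t^c$ to $\ell$ is nonzero and vanishes at $\sigma(0)$,
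so it is not constant. Therefore $\ord_\ell$ is the Gauss extension of
$\ord_0$ to the field $\bC(C)(w/t^c)=\bC(Z)$. The same argument applies to
$\ell'$, with the same constant $c$. Hence $\ell=\ell'$.

\smallskip
\emph{Step 4: the pair $(\cX',\cE'+X'_0)$ is dlt.}
Take a dlt modification that is an isomorphism over the snc locus. The
points $\sigma(0)$ are lc centers on it. By \cite[Thm.~4.40]{Kol13}, the
minimal lc centers that meet the special fiber are all $\bP^1$--linked. So
they are points, and any two of them are joined by a chain of
one--dimensional lc centers in the special fiber, each containing exactly
two zero--dimensional lc centers.

By Step~2, a curve of this kind through $\sigma(0)$ is one of the curves
$\ell$ of Step~3. Its second zero--dimensional center is then $\sigma'(0)$.
So every minimal lc center is one of the points $\sigma(0)$. Every lc center
of $(\cX',\cE'+X'_0)$ thus meets the snc locus, which means that the pair is
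dlt. Together with Lemma~\ref{lem:A}, this shows that $\cX'$ is a good
model.
\end{proof}

\section{The period map}\label{sec:period}

\subsection{A dimension count}

\begin{lemma}\label{lem:count}
For a prepared family over $(B,G)$, let $d$ be the dimension of the image of
$G$ in $M$. Then the generic rank of $\varphi|_G$ is at least $d$. If it
equals $d$, then Theorem~\ref{thm:triples} applies to any curve transversal
to $G$ at a general point.
\end{lemma}

\begin{proof}
Work at the generic point of $G$. Let $K\subset T_B(-\log G)|_G$ be the
preimage of the tangent space to the fibers of $G\to M$. It has codimension
$d$ and contains $t\partial_t$. By Lemma~\ref{lem:torelli}, the kernel of
$\varphi|_G$ is contained in $K$. This gives the inequality. In case of
equality the kernel is $K$, so it contains $t\partial_t$.
\end{proof}

We will apply this as follows. Let $S$ be a smooth variety carrying a marked
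family of smooth triples, with a dominant morphism to a variety $P$. Let
$\oS$ be the closure of the image of $S$ in $P\times M$, and let
$Z\subsetneq\oS$ be a closed subvariety. Choose a normal birational model of
$S$ that is proper over $\oS$, and on which the preimage of $Z$ is a
divisor. Some component of this divisor dominates $Z$. Preparing the family
along that component, we obtain $(B,G)$ with maps $B^*\to S$ and $B\to\oS$,
such that $G$ dominates $Z$. We call this a \emph{prepared family centered
at} $Z$.

\subsection{Surjectivity}

\begin{theorem}\label{thm:surj}
Let $(X,E)$ be a marked maximal pair, and let $q$ be any point of $T$. Then
there is a good model $(\cX,\cE)\to(C,0)$ whose fibers over $C^*$ are marked
deformations of $(X,E)$, and whose special fiber has period $q$. Moreover,
given an ample line bundle $L$ on $X$, one can arrange that a multiple of
$L$ deforms to a relatively semiample and big line bundle on $\cX$.
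\end{theorem}

\begin{proof}
Put $r=\dim T$; we may assume that $r>0$. Replace $L$ by a very ample
multiple with $H^1(X,L)=0$, and embed $X$ in $\bP^N$ by $|L|$. Deformations
of $(X,E)$ are unobstructed \cite{KKP08,LRW19}. Since
$H^1(L)=H^2(\cO_X)=0$, the embedding deforms along with the pair. So the
Hilbert scheme gives a family over a connected smooth variety $S_0$ that
contains $(X,E)$ and has surjective Kodaira--Spencer map. Passing to a
connected finite \'etale cover, we extend the marking over $S_0$.

Let $S\subset S_0\times(\bP^N)^\vee$ be the dense open set where the
hyperplane section gives a smooth triple. By Lemma~\ref{lem:sequence}, the
Kodaira--Spencer map of these triples is surjective. It vanishes along the
general fiber of $S\to M$. Hence the closure $\oS\subset T\times M$ has
dimension at least
$$
D=\dim\Gr_F^{n-1}V .
$$

The projection $\oS\to T$ is proper and dominant, so it is surjective. Let
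$Z$ be a component of the fiber over $q$. It is a subvariety of $M$, and
$$
\dim Z\ge D-r .
$$
Take a prepared family $(B,G)$ centered at $Z$. Its period map $p$ is
regular on $B$ and equals $q$ on $G$.

By Lemma~\ref{lem:sequence} and (H1), the map
$$
\Gr_F^{n-1}\oV\to\Hom(\Lambda,\cO_B)
$$
is a surjection of vector bundles on all of $B$. By \eqref{eq:dlog}, its
composition with $\varphi$ is given, up to a constant, by the forms
$d\log p_\delta$. Write $p_\delta=q_\delta(1+th)$ with $h\in\cO_B$. Then
$$
d\log p_\delta=\frac{t\,(h\,d\log t+dh)}{1+th},
$$
which vanishes along $G$ as a logarithmic form. So the image of
$\varphi|_G$ lies in a subbundle of rank $D-r$. By Lemma~\ref{lem:count},
$$
D-r\ \ge\ \rk\varphi|_G\ \ge\ \dim Z\ \ge\ D-r .
$$
Equality holds throughout. Theorem~\ref{thm:triples} now gives a good model
over a curve transversal to $G$, after a base change, and its special fiber
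has period $q$. The required line bundle is the pullback of a multiple of
$\Theta$ from the stable model.
\end{proof}

The component $Z$ was arbitrary, so the proof also gives the following.

\begin{corollary}
The morphism $\oS\to T$ is equidimensional. In every component of every
fiber, the general point is a normal stable triple, which is the special
fiber of the contraction of a good model by a small morphism.
\end{corollary}

The case $q=1$ gives a higher--dimensional version of the distinguished
surface of \cite{GHK15,HK22}.

\begin{corollary}
Every deformation class of maximal pairs has a good special fiber at which
all the integrals $\int_\delta\Omega$, for
$\delta\in W_{-2n+2}H_n(U,\bZ)$, tend to integers.
\end{corollary}

\subsection{A criterion for good reduction}

The same count removes the auxiliary divisor from
Theorem~\ref{thm:triples}. The result should be compared with the criterion
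for finite Weil--Petersson distance of compact Calabi--Yau manifolds
\cite{Wan97,Tos15,Tak15}.

\begin{theorem}\label{thm:criterion}
A marked family of maximal pairs over $C^*$, with unipotent monodromy at
$0$, has potentially good reduction if and only if $\nabla\Omega$, as a form
with values in $\oH$, has no pole at $0$.
\end{theorem}

\begin{proof}
Assume that there is no pole. After shrinking $C$, choose a relatively very
ample line bundle $L$ over $C^*$, with vanishing $H^1$ on the fibers and
with free direct image of rank $N+1$. Let $S\subset C^*\times\bP^N$
parametrize the smooth triples with $\Theta\in|L|$. Put
$$
d=N-h^0(T_X(-\log E)).
$$
The fibers of $S\to C\times M$ are contained in orbits of the algebraic
groups $\Aut(X,E,L)$. So the closure $\oS\subset C\times M$ has dimension at
least $d+1$. Let $Z$ be a component of its fiber over $0$. Then
$\dim Z\ge d$.

Take a prepared family $(B,G)$ centered at $Z$. The $\oH$--valued form
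$\nabla\Omega$ on $B$ is the pullback of a regular form on $C$, and $G$ maps
to $0$. So it vanishes along $G$ as a logarithmic form. Hence the image of
$\varphi|_G$ lies in the kernel of $\Gr_F^{n-1}\oV\to\Gr_F^{n-1}\oH$. By
Lemma~\ref{lem:sequence} and (H1), this kernel is a subbundle of rank $d$.
So equality holds in Lemma~\ref{lem:count}. A curve transversal to $G$ maps
nonconstantly to $C$, and after a further base change it carries a good
model.

Conversely, let $\cX$ be a good model. After a base change, choose a
semistable model $\cY\to\cX$ that is an isomorphism over the snc locus of
$(\cX,\cE+X_0)$. Lemmas~\ref{lem:A} and~\ref{lem:lift} hold in this setting,
with the same proofs, if one omits $\Theta$ and replaces $\oV$ by $\oH$.

Let $P\subset Y_0$ be the strict transform of $X_0$. By the dlt condition,
every other component of $Y_0$ has positive log discrepancy, so it is
contained in $A$. The bundle $T_{\cY}(-\log\Sigma)|_P$ has a canonical
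section $y\partial_y$, where $y$ is a local equation of $P$, and this
section maps to $t\partial_t$. Its product with $1_A$ vanishes where $P$
meets the other components. So the product extends by zero to a lift
$\tilde\xi$ on $Y_0$. By Lemma~\ref{lem:lift}, there is no pole.
\end{proof}

Say that $(X,E)$ is of \emph{Tate type} if $h^1(T_X(-\log E))=\dim T$. By the
proof of Lemma~\ref{lem:hodge}, this holds whenever $h^{d-1,1}(Z)=0$ for all
strata $Z$ of dimension $d\ge3$. For instance, it holds for all threefolds
with $b_3(X)=0$.

\begin{corollary}\label{cor:tate}
A marked family of maximal pairs of Tate type over $C^*$ has potentially
good reduction if and only if its period map extends to a morphism $C\to T$.
\end{corollary}

\begin{proof}
We may assume that the monodromy is unipotent. By (H1), the map
$\Gr_F^{n-1}\oH\to\Hom(\Lambda,\cO_C)$ is an isomorphism. By
\eqref{eq:dlog}, the residue of $\nabla\Omega$ vanishes if and only if every
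$p_\delta$ is a unit at $0$.
\end{proof}

\section{Families over complete curves}\label{sec:complete}

There are complete nonisotrivial families of polarized K3 surfaces with at
worst nodes. The following theorem shows that maximal pairs behave
differently. Given Theorem~\ref{thm:criterion}, its proof is the usual
weight argument for the rigidity of normal functions.

\begin{theorem}\label{thm:complete}
Let $C$ be a smooth projective curve, with a family of maximal pairs over a
dense open subset $j:C^*\hookrightarrow C$. If the family has potentially
good reduction at every point of $C\setminus C^*$, then all its fibers are
isomorphic.
\end{theorem}

\begin{proof}
After a finite base change, the family is marked and has unipotent local
monodromies. By Theorem~\ref{thm:criterion}, $\nabla\Omega$ is a regular
form on $C$ with values in $F^{n-1}\cap W_{2n-2}\oH$. It suffices to show
that it is zero, because then the Kodaira--Spencer map vanishes.

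Suppose that it is not. Let $w\le2n-2$ be minimal such that $\nabla\Omega$
takes values in $W_w$. Put $P=\Gr^W_wH$, and let $\theta\ne0$ be the image
of $\nabla\Omega$ in $H^0(C,\Omega^1_C\otimes F^{n-1}\overline P)$. The image
of $\Omega$ in $H/W_w$ is flat, and the connecting homomorphism
$$
H^0(C^*,H/W_w)\to H^1(C^*,P)
$$
sends it to the class of $\theta$. This is a morphism of mixed Hodge
structures, and its source is a mixed Hodge substructure of any fiber
\cite[\S4]{SZ85}. By Lemma~\ref{lem:hodge}, $\Omega$ lies in the component
$I^{n,n}$ of Deligne's splitting. Hence so does the class of $\theta$.

On the other hand, $\theta$ has no poles, so its class restricts to zero
around each puncture. It therefore lies in $H^1(C,j_*P)$, which is pure of
weight $w+1<2n$ by \cite{Zuc79}. So the class of $\theta$ is zero.

Finally, $F^nP=0$. The degeneration of the Hodge spectral sequence
\cite{Zuc79} then gives
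$$
F^nH^1(C^*,P)=H^0\big(C,\Omega^1_C(\log(C\setminus C^*))
\otimes F^{n-1}\overline P\big).
$$
Hence $\theta=0$, a contradiction.
\end{proof}

\section{Connection with the conjecture of Hacking, Keel and Yu}

Our results describe the image of the period map and the dimension of its
fibers. They do not show that the fibers are irreducible, and they do not
determine which periods are attained by smooth pairs.

The first of these questions is the obstacle to unirationality. For pairs of
Tate type, the marked polarized moduli space is birational to a finite cover
of $T$. By Corollary~\ref{cor:tate}, every point of this cover corresponds
to a good special fiber. If the cover were \'etale, it would itself be a
torus, and the unirationality conjectured in \cite{HKY} would follow for
these pairs. The period map is a local isomorphism at the smooth members. We
do not know whether it can ramify along a divisor of singular ones.

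\end{document}
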